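# Lower Bounds and Hall Rays for Inhomogeneous Approximation in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a real $m\times n$ matrix $A$ and $\gamma\in\mathbb R^m$ put
$$M(A,\gamma)=\liminf_{|q|\to\infty}|q|^n\|Aq-\gamma\|^m .$$
Let $\rho(A)$ be the supremum over $\gamma\notin A\mathbb Z^n+\mathbb Z^m$, and let $C=\inf_A\rho(A)$. For $m=n=1$ this is Davenport's constant. We determine $C$, for all norms, up to a factor polynomial in $d=m+n$. For the maximum norms,
$$\frac{2^{-d}}{222\,d\log d}\le C\le 2^{-d}.$$
Thus for $n\times n$ matrices the best universal lower bound for $\sup_\gamma\liminf|q|\,\|Aq-\gamma\|$ tends to Minkowski's constant $1/4$. For almost every $A$ the values $M(A,\gamma)$ fill exactly $[0,C]$. For every non-singular $A$ they include an interval $[0,t_0]$, with $t_0>0$ absolute when $m=n=1$.

## 1. Introduction

Fix $m,n\ge1$ and norms $|\cdot|$ on $\mathbb R^m$ and $\mathbb R^n$. Put $d=m+n$, let $V$ be the product of the volumes of the two unit balls, and let $\|x\|$ be the distance from $x$ to $\mathbb Z^m$. For a real $m\times n$ matrix $A$ and $\gamma\in\mathbb R^m$, the *inhomogeneous approximation constant* is
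$$M(A,\gamma):=\liminf_{q\in\mathbb Z^n,\ |q|\to\infty}|q|^n\|Aq-\gamma\|^m. \tag{1.1}$$
With $\Gamma_A=A\mathbb Z^n+\mathbb Z^m$, define the *spectrum* of $A$, its supremum, and the best bound valid for all $A$:
$$\mathbf L(A):=\{M(A,\gamma):\gamma\notin\Gamma_A\},\qquad \rho(A):=\sup\mathbf L(A),\qquad C:=\inf_A\rho(A). \tag{1.2}$$

For a single irrational $\alpha$, Minkowski's theorem gives $\rho(\alpha)\le1/4$. Davenport [7] showed that $\rho(\alpha)$ is also bounded below by a positive absolute constant. His value was improved by Ennola [11] and then by Pinner [19], whose paper is our starting point. Together with an example of Pitman [20], Pinner's bound gives
$$\frac1{25.159\ldots}\le C\le\frac1{12.921\ldots}\qquad(m=n=1). \tag{1.3}$$

It is classical that $C>0$ in every dimension; see Cassels [3, Ch. V, Theorem X]. The $\gamma$ with $M(A,\gamma)>0$ have full Hausdorff dimension [1] and form a winning set [10]. For the recent measure theory see Kim and Neckrasov [14].

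Explicit constants have come from transference, which loses heavily as the dimension grows. For example, for square matrices whose best approximations grow very quickly, Bugeaud, Kim, Lim and Rams [2, §1.2] obtain $\liminf|q|\,\|Aq-\gamma\|\ge\varepsilon$ on a set of full dimension for any $\varepsilon<1/(16n^2)$. We show that no decay with $n$ is necessary, for any matrix.

**Theorem 1.** *For any norms and every real $m\times n$ matrix $A$,*
$$\rho(A)\ge\frac1{222\,V\,d\log d}. \tag{1.4}$$

This is optimal up to a polynomial factor, and almost every matrix is extremal.

**Theorem 2.** *For Lebesgue almost every $A$,*
$$\mathbf L(A)=[0,C]. \tag{1.5}$$
*For the maximum norms $C\le 1/V=2^{-d}$. For arbitrary norms $C\le c_0d^2/V$, with $c_0$ absolute.*

Hence, uniformly in the norms,
$$C^{1/d}=V^{-1/d}\left(1+O\Big(\frac{\log d}d\Big)\right).$$
For $n\times n$ matrices and maximum norms this reads
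$$\frac14\left(1-\frac{\log(444\,n\log 2n)}{n}\right)\le\inf_A\ \sup_{\gamma\notin\Gamma_A}\ \liminf_{|q|\to\infty}|q|\,\|Aq-\gamma\|\le\frac14 . \tag{1.6}$$
For simultaneous approximation to $\alpha\in\mathbb R^m$, the corresponding constant for $|q|^{1/m}\|q\alpha-\gamma\|$ tends to $1/2$.

The lower part of the spectrum is an interval under a much weaker hypothesis. Recall that $A$ is *singular*, in Khintchine's sense, if for each $\varepsilon>0$ and all large $Q$ there is $q\in\mathbb Z^n$ with $0<|q|\le Q$ and $\|Aq\|^m\le\varepsilon Q^{-n}$.

**Theorem 3.** *If $A$ is not singular, then $\mathbf L(A)\supseteq[0,t_0]$ for some $t_0>0$. When $m=n=1$, with the usual absolute value, one $t_0$ serves for every irrational number.*

Some hypothesis is needed, since a rational matrix has spectrum $\{\infty\}$. For $m=n=1$, Crisp, Moran and Pollington [5] obtained such a *Hall ray* with a length depending on $\alpha$. They also showed that the spectrum is an interval when $\alpha$ has unbounded partial quotients. (They treat the one-sided problem and note the extension to the two-sided one.) Cheung, Wang and Zhang [4] have recently obtained a Hall ray for homogeneous approximation of pairs.

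We do not determine $C$ exactly in any fixed dimension, and for $d=2$ the bound (1.4) is weaker than (1.3). We also do not know whether the factor $d\log d$ can be removed.

Theorem 1 is a consequence of a bound for lattices, stated in Section 3. Section 5 gives an application to binary quadratic forms.

## 2. Notation

For $v=(x,y)\in\mathbb R^m\times\mathbb R^n$ and $s\in\mathbb R$ put
$$|v|=\max\{|x|,|y|\},\qquad N(v)=|x|^m|y|^n,\qquad g_sv=(e^{s/m}x,\,e^{-s/n}y).$$
Then $N(v)=\inf_s|g_sv|^d$, and the infimum is attained if $x,y\ne0$.

All lattices have determinant one. A *grid* of $\Lambda$ is a translate of $\Lambda$, that is, a point of the torus $\mathbb R^d/\Lambda$. Set
$$\delta_s(G)=\min_{v\in G}|g_sv|,\qquad M(\Lambda)=\sup_G\inf_{v\in G}N(v)=\sup_G\inf_s\delta_s(G)^d, \tag{2.1}$$
where $G$ runs over the grids of $\Lambda$. From the definition,
$$|\delta_s(G+v)-\delta_s(G)|\le|g_sv|,\qquad \delta_s(G)\ge e^{-|s-s'|}\delta_{s'}(G). \tag{2.2}$$

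Suppose that $\Lambda_j\to\Lambda$ and that $G_j$ is a grid of $\Lambda_j$. A subsequence of the $G_j$ converges to a grid $G$ of $\Lambda$, and along it $\delta_s(G_j)\to\delta_s(G)$ for each $s$. It follows that the supremum in (2.1) is attained and that $M$ is upper semicontinuous.

We shall twice join a sequence of grids of one lattice into a single grid. If $G_{j+1}=G_j+(x_j,y_j)$ for $j\ge0$ and $\sum|x_j|<\infty$, then
$$G:=G_0+\sum_{j\ge0}(x_j,0)=G_k-\sum_{j<k}(0,y_j)+\sum_{j\ge k}(x_j,0)\qquad\text{for every }k. \tag{2.3}$$
This is the shadowing formula of hyperbolic dynamics.

Finally, let
$$u_A=\begin{pmatrix}I&A\\0&I\end{pmatrix},\qquad \Lambda_A=u_A\mathbb Z^d .$$
The next lemma is the usual link between matrices and lattices.

**Lemma 1.** *Let $G=(-\gamma,y)+\Lambda_A$. If $\gamma\in\Gamma_A$ then $\delta_s(G)\to0$ as $s\to\infty$. Otherwise*
$$M(A,\gamma)=\liminf_{s\to\infty}\delta_s(G)^d .$$

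**Proof.** By (2.2) we may take $y=0$. The points of $G$ are then the $v=(x,q)$ with $q\in\mathbb Z^n$ and $x\equiv Aq-\gamma \pmod{\mathbb Z^m}$. If $\gamma\in\Gamma_A$, one of them has $x=0$, which gives the first claim.

Otherwise none has $x=0$. If $|g_sv|\le\lambda$ along a sequence with $s\to\infty$, then $x\to0$. Hence $|q|\to\infty$, while $|q|^n\|Aq-\gamma\|^m\le N(v)\le\lambda^d$.

Conversely, suppose that $N(v)\le\lambda^d$ along a sequence with $|q|\to\infty$. The minimizing times $s$ satisfy $e^{-s/n}|q|\le|g_sv|\le\lambda$, so they tend to infinity. ∎

## 3. Bounds for lattices and for dimension

**Theorem 4.** *Every lattice $\Lambda$ has a grid on which*
$$|x|^m|y|^n\ge\kappa_0:=\frac1{222\,V\,d\log d}. \tag{3.1}$$

The same construction produces many targets.

**Theorem 5.** *For every $A$ and $0<\kappa\le\kappa_0$,*
$$\dim_H\{\gamma:M(A,\gamma)\ge\kappa\}\ge m(1-22V\kappa). \tag{3.2}$$

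This makes $1/4$ a sharp threshold in (1.6). Consider the $\gamma\notin\Gamma_A$ with $\liminf|q|\,\|Aq-\gamma\|\ge\varepsilon$. If $\varepsilon<1/4$ and $n$ is large, they have dimension at least $n-22n(4\varepsilon)^n$ for every $n\times n$ matrix. If $\varepsilon>1/4$, there are none for almost every matrix.

To prove these theorems we cover the region $N<\kappa$ by boxes whose images in the torus all have the same measure. This choice absorbs any degeneracy of the lattice. We then join independent random grids by (2.3). Up to a small error, whether the resulting grid meets a given box depends on only a few of them, so the local lemma of Erdős and Lovász [12] applies. The use of that lemma in Diophantine approximation is due to Peres and Schlag [18], and Moshchevitin [16] applied it to inhomogeneous problems.

## 4. Proofs

### Proof of Theorem 1

We use Theorem 4, which is proved below independently of Theorems 1–3. Applying Lemma 1 to a grid attaining $M(\Lambda_A)$ gives $\gamma\notin\Gamma_A$ with
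$$M(A,\gamma)\ge M(\Lambda_A)\ge\kappa_0. \tag{4.1}$$
∎

### A lemma for Theorem 2

Call $A$ *transitive* if every lattice is a limit point of $g_s\Lambda_A$ as $s\to\infty$.

Almost every $A$ is transitive. Indeed, by Moore's theorem $g_s$ is ergodic on $SL_d(\mathbb R)/SL_d(\mathbb Z)$, so $g_sg\mathbb Z^d$ accumulates everywhere for almost every $g$. Almost every $g$ factors as $hu_A$ with $h$ block lower triangular, and $g_shg_{-s}$ converges as $s\to\infty$. Fubini's theorem gives the claim.

Write $\delta_s(\gamma)$ for $\delta_s((-\gamma,0)+\Lambda_A)$.

**Lemma 2.** *Let $A$ be transitive and $\varepsilon,S>0$. There are $\xi\in\Gamma_A$, an integer $k_1\ge1$ with $k_1|\xi|\le\varepsilon$, and $\sigma\ge S$, such that for every $\gamma$:*

(i) *$|\delta_s(\gamma+\xi)-\delta_s(\gamma)|\le\varepsilon$ for all $s$;*

(ii) *$\delta_\sigma(\gamma+k\xi)<\varepsilon$ for some $0\le k\le k_1$.*

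**Proof.** Let $\pi(x,y)=(x,0)$, and for $h\in SL_d(\mathbb R)$ put $\vartheta(h)=h^{-1}\pi he_1$. This analytic map takes every value $\vartheta\notin\mathbb Re_1$: choose $h$ sending $\vartheta$ into $\mathbb R^m\times0$ and $e_1-\vartheta$ into $0\times\mathbb R^n$. Hence, for almost every $h$, the number $1$ and the coordinates of $\vartheta(h)$ are linearly independent over $\mathbb Q$.

Choose such an $h$ in the non-empty open set where $N(he_1)<\varepsilon^d$. By Kronecker's theorem there is $k_1$ such that every point of $\mathbb R^d$ is at distance less than $\varepsilon$ from
$$\bigcup_{0\le k\le k_1}\big(k\,\pi he_1+h\mathbb Z^d\big).$$
This property and the bound on $N(he_1)$ persist for all $h'$ in a bounded neighbourhood of $h$.

There are arbitrarily large $\sigma$ with $g_\sigma\Lambda_A=h'\mathbb Z^d$ for such an $h'$. Put $(\xi,\eta)=g_{-\sigma}h'e_1\in\Lambda_A$. Then (ii) holds, and $k_1|\xi|\le\varepsilon$ when $\sigma$ is large.

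Translating a grid by $(-\xi,0)$ is the same as translating it by $(0,\eta)$. By (2.2), this changes $\delta_s$ by at most
$$\min\{e^{s/m}|\xi|,\ e^{-s/n}|\eta|\}\le N(\xi,\eta)^{1/d}<\varepsilon. \qquad∎$$

### Proof of Theorem 2

Let $A$ be transitive, let $\gamma\notin\Gamma_A$, and let $\Lambda$ be any lattice. Along some sequence $s_j\to\infty$, the grids $g_{s_j}((-\gamma,0)+\Lambda_A)$ converge to a grid $G$ of $\Lambda$. For each $s$,
$$\delta_s(G)^d=\lim_j\delta_{s+s_j}(\gamma)^d\ge M(A,\gamma).$$
Thus $\rho(A)\le M(\Lambda)$. Together with (4.1), this gives
$$\rho(A)=C=\inf_\Lambda M(\Lambda), \tag{4.2}$$
and $M(A,\gamma_0)=C$ for some $\gamma_0\notin\Gamma_A$.

If the balls of radius $r$ about the points of $\Lambda$ cover $\mathbb R^d$, then $M(\Lambda)\le r^d$. For the maximum norms take $\Lambda=\mathbb Z^d$ and $r=1/2$. In general, Ordentlich, Regev and Weiss [17] proved that every convex body in $\mathbb R^d$ has a lattice covering of density at most $c_0d^2$. So we can arrange $Vr^d\le c_0d^2$. This proves the upper bounds.

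Now let $0<\tau<C^{1/d}$. Following the idea of [5, §5], we lower the constant of $\gamma_0$ to $\tau^d$ in small steps. Fix $S_0$ with $\delta_s(\gamma_0)>\tau$ for $s\ge S_0$. We construct $\gamma_j\in\gamma_0+\Gamma_A$ and times $s_j\ge j$ such that
$$\delta_s(\gamma_j)>\tau\quad(s\ge S_0),\qquad \delta_{s_i}(\gamma_j)<\tau+1/i\quad(1\le i\le j). \tag{4.3}$$

Given $\gamma_j$, take $S>\max\{S_0,s_1,\dots,s_j,j+1\}$. Take $\varepsilon<\min\{\tau,2^{-j-1}\}$ so small that the inequalities (4.3) at times up to $S$ survive any change of $\gamma_j$ by at most $\varepsilon$. With $\xi$ and $k_1$ from Lemma 2, put
$$F(k)=\inf_{s\ge S}\delta_s(\gamma_j+k\xi).$$
Since $M(A,\gamma_j)=C$, we have $F(0)>\tau$. By Lemma 2, consecutive values of $F$ differ by at most $\varepsilon$, and $F(k)<\tau$ for some $k\le k_1$. Hence $\tau<F(k)\le\tau+\varepsilon$ for some $k<k_1$. Then $\gamma_{j+1}=\gamma_j+k\xi$ satisfies (4.3) with a suitable $s_{j+1}\ge S$.

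The $\gamma_j$ converge, and their limit $\gamma$ has $\liminf\delta_s(\gamma)=\tau$. By Lemma 1, $\tau^d\in\mathbf L(A)$.

Finally, the open sets $\{\gamma:\delta_s(\gamma)<1/j\text{ for some }s\ge j\}$ are dense by Lemma 2. By Baire's theorem their intersection is not contained in the countable set $\Gamma_A$. So $0\in\mathbf L(A)$. ∎

### Lemmas for Theorem 3

As in Hall [13] and in [5], we make a level set meet a product of two Cantor sets. These sets are defined by dual best approximations, as in [3]. Write $\langle t\rangle$ for the distance from $t\in\mathbb R$ to $\mathbb Z$. For linear forms and components of dual vectors, $|\cdot|$ denotes the dual norm.

**Lemma 3.** *Let $\theta>0$ be sufficiently small in terms of the norms. On each of $\mathbb R^m$ and $\mathbb R^n$ let a family of pairs $(\zeta,\omega)$ be given, where $\zeta$ is a non-zero linear form, $0<\omega<1/\theta$ and $\omega|\zeta|\le1$. Suppose that, in each family and for each $i\ge0$, at most $2\log(1/\theta)+2$ pairs have $\omega\in[\theta^i,\theta^{i-1})$.*

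*Then there are $x,y$ with $N(x,y)=1$ and $\frac12\le|x|,|y|\le\frac32$ such that $\langle\zeta\cdot x\rangle\ge\theta^2\omega|\zeta|$ for every pair in the first family, and $\langle\zeta\cdot y\rangle\ge\theta^2\omega|\zeta|$ for every pair in the second.*

**Proof.** Implied constants depend only on the norms. Put $r_i=\theta^i/2$ and start with $|x_0|=|y_0|=1$. We shall choose $(x_{i+1},y_{i+1})$ on $N=1$, within $r_i/2$ of $(x_i,y_i)$, so that
$$\langle\zeta\cdot x_{i+1}\rangle\ge3\theta r_i|\zeta|\qquad\text{whenever }\omega\in[\theta^i,\theta^{i-1}), \tag{4.4}$$
and likewise for $y_{i+1}$. All these points lie within $1/2$ of the first. Their limit $(x,y)$ lies within $\theta r_i$ of $(x_{i+1},y_{i+1})$. So (4.4) gives $\langle\zeta\cdot x\rangle\ge\theta^{i+1}|\zeta|\ge\theta^2\omega|\zeta|$, and similarly for $y$.

To make the choice, write $r=r_i$. Take $x$ and $y^*$ independently and uniformly in the balls of radius $\lambda r$ about $x_i$ and $y_i$, and put
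$$y=|x|^{-m/n}\,y^*/|y^*|.$$
Then $N(x,y)=1$. For a small fixed $\lambda$, the point $(x,y)$ lies within $r/2$ of $(x_i,y_i)$.

The density of $x$ is $O(r^{-m})$. To bound that of $y$, use polar coordinates for the two norms. The directions meeting the ball about $x_i$ have measure $O(r^{m-1})$, because the part of their cone with radii in $[|x_i|,|x_i|+r]$ lies within $3r$ of $x_i$. So $|x|$, and hence $|y|$, has density $O(1/r)$. Each ray meets the ball about $y_i$ in length $O(r)$, so $y^*/|y^*|$ has density $O(r^{1-n})$. By independence, $y$ has density $O(r^{-n})$.

A form occurring in (4.4) has $|\zeta|r\le1/2$. For $\theta<1/6$, it can therefore violate (4.4) only in a single slab of half-width $3\theta r$. This has probability $O(\theta)$. The total probability of failure is $O(\theta\log(1/\theta))$, which is less than $1$ for small $\theta$. ∎

**Lemma 4.** *Let $\Omega$ be a compact set of lattices. There are $\tau_0,c_2>0$ with the following property. For each $0<\tau\le\tau_0$ there is $T>0$ such that every $\Lambda\in\Omega$ has a grid $G$ satisfying:*

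(i) *$\delta_s(G)\ge\tau$ for all $s$, with equality for some $|s|\le d$;*

(ii) *if $g_\sigma\Lambda\in\Omega$, then $\delta_s(G)\ge c_2$ whenever $s\ge\sigma\ge T$ or $s\le\sigma\le-T$.*

**Proof.** Choose $0<c<1$ such that all non-zero vectors of the lattices in $\Omega$, and of their duals, have norm at least $c$. Fix $\theta<\sqrt c$ as in Lemma 3, and put $\beta=\theta^2$ and $\varepsilon=\beta c/8$.

By Minkowski's convex body theorem, for each $k$ the dual lattice $\Lambda^*$ contains a non-zero $(\xi,\eta)$ with $|\xi|\le e^k$ and $|\eta|\le c_1e^{-km/n}$. Here $c_1$ depends only on the norms, and we take it to serve also with the two factors interchanged. Fix a positive integer $k_0$ with $c_1e^{-k_0/d}\le\varepsilon$.

For $k\ge k_0$, let $w_k=(\xi_k,\eta_k)\in\Lambda^*\setminus\{0\}$ minimize $|\eta|$ subject to $|\xi|\le e^k$, keeping $w_k=w_{k-1}$ when possible. Then $|\eta_k|\le\varepsilon<c$, so $|\xi_k|\ge c$. If $w_k\ne w_{k-1}$ then $|\xi_k|>e^{k-1}$. Thus $|\xi_k|$ is non-decreasing, and each interval $(e^{j-1},e^j]$ contains $|\xi_k|$ for at most one of the distinct vectors $w_k$.

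For $\tau<1$ put
$$h_k=\min\{1,\tau|\xi_k|^{1/2}\},\qquad \zeta_k=\tau\xi_k,\qquad \omega_k=\frac{h_k}{|\zeta_k|}=\min\Big\{\frac1{\tau|\xi_k|},\frac1{|\xi_k|^{1/2}}\Big\}.$$
We have $\omega_k\le c^{-1/2}$ and $\omega_k|\zeta_k|\le 1$. As a function of $\log|\xi_k|$, the quantity $\log\omega_k$ has slope at most $-1/2$. So the pairs coming from distinct $w_k$ satisfy the hypotheses of Lemma 3. Define a second family in the same way, with the factors interchanged.

Take $(x,y)$ from Lemma 3, and put $v=(\tau x,\tau y)$ and $G=v+\Lambda$. Since $h_k\ge\tau c$,
$$\langle w_k\cdot v\rangle\ge\beta h_k-2\varepsilon\tau\ge\beta h_k/2 .$$

For $s\ge0$ let $k=k_0+\lceil s/m\rceil$, and put $Q=e^{k_0+1}$. Then $e^{-s/m}|\xi_k|\le Q$ and $e^{s/n}|\eta_k|\le\varepsilon$. The form $w_k$ is constant modulo $1$ on $G$, so
$$\beta h_k/2\le\big(e^{-s/m}|\xi_k|+\varepsilon\big)\,\delta_s(G). \tag{4.5}$$
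If $h_k=1$, this gives $\delta_s(G)\ge c_2:=\beta/(2Q+2)$.

Choose $S$ with $Q^{1/2}e^{-S/(2d)}\le\beta/8$. If $s\ge S$ and $h_k<1$, the bracket in (4.5) is at most
$$|\xi_k|^{1/2}\big(Q^{1/2}e^{-s/(2m)}+\beta/8\big)\le\beta|\xi_k|^{1/2}/4,$$
and so $\delta_s(G)\ge2\tau$. The second family gives the same bounds for $s\le-S$.

For $|s|\le S$, every $v'\in G$ other than $v$ has $|g_sv'|\ge e^{-S}(c-2\tau)$. Also $|g_sv|\ge N(v)^{1/d}=\tau$, with equality at a time $|s|\le(mn/d)\log3\le d$. Hence (i) holds with $\tau_0=\min\{c_2,\,ce^{-S}/3\}$.

For (ii), put $T=d\log(1/(c\tau^2))$. Suppose that $\sigma\ge T$ and $g_\sigma\Lambda\in\Omega$, and let $k=k_0+\lceil\sigma/m\rceil$. The vector $(e^{-\sigma/m}\xi_k,e^{\sigma/n}\eta_k)$ lies in the dual of $g_\sigma\Lambda$, and its second component has norm less than $c$. So $|\xi_k|\ge ce^{\sigma/m}\ge\tau^{-2}$. Thus $h_{k'}=1$ for all $k'\ge k$, and $\delta_s(G)\ge c_2$ for $s\ge\sigma$. Negative $\sigma$ is treated symmetrically. ∎

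### Proof of Theorem 3

By Dani [6], $A$ is singular exactly when $g_s\Lambda_A$ eventually leaves every compact set. So there is a compact set $\Omega$ containing $g_s\Lambda_A$ for arbitrarily large $s$. We show that $t_0$ can be chosen to depend only on $\Omega$ and the norms.

Let $R$ bound the covering radii of the lattices in $\Omega$. With $\tau_0,c_2$ from Lemma 4, choose $S'>0$ such that $2Re^{-S'/d}\le c_2/2$, and let
$$0<\tau\le\tau_1:=\min\{\tau_0,\ c_2e^{-S'}/2\}.$$
Choose positive times $s_{-1}<s_0<s_1<\cdots$ with $g_{s_i}\Lambda_A\in\Omega$, whose gaps exceed $\max\{T,d\}$ and tend to infinity.

Lemma 4, applied at time $s_{4j}$, gives a grid $G_j$ of $\Lambda_A$ for each $j\ge0$. The minimum of $\delta_s(G_j)$ on $I_j=[s_{4j-1},s_{4j+1}]$ is $\tau$, and $\delta_s(G_j)\ge c_2$ outside $I_j$.

Put $\sigma_j=s_{4j+2}$, and write $G_{j+1}=G_j+(x_j,y_j)$ with $|g_{\sigma_j}(x_j,y_j)|\le R$. Define $G$ by (2.3). For $s\in[\sigma_{j-1},\sigma_j]$, let $\Delta$ be the distance from $s$ to the nearer endpoint. Summing the two geometric series in (2.3) gives
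$$|\delta_s(G)-\delta_s(G_j)|\le2Re^{-\Delta/d}.$$
There are three ranges of $s$ to consider, for large $j$.

- On $I_j$ the error tends to zero with $j$.
- Outside $I_j$, with $\Delta\ge S'$, we get $\delta_s(G)\ge c_2/2$.
- For $\Delta<S'$, the previous case and (2.2) give $\delta_s(G)\ge c_2e^{-S'}/2\ge\tau$.

Therefore $\liminf\delta_s(G)=\tau$, and $\tau^d\in\mathbf L(A)$ by Lemma 1.

For the value $0$, note that every $\gamma$ lies within $Re^{-s_i/m}$ of $\Gamma_A$, so $\Gamma_A$ is dense. The open sets at the end of the proof of Theorem 2 contain $\Gamma_A$, by Lemma 1, so the Baire argument applies again. We may thus take $t_0=\tau_1^d$.

Finally, let $A=\alpha$ be an irrational number, with convergent denominators $q_k$. For large $k$, every non-zero $(x,q)\in\Lambda_\alpha$ has $|q|\ge q_{k+1}$ or $|x|\ge\|q_k\alpha\|$. Also $q_{k+1}\|q_k\alpha\|>1/2$. So when $e^{2s}=q_{k+1}/\|q_k\alpha\|$, the lattice $g_s\Lambda_\alpha$ has no non-zero vector shorter than $1/\sqrt2$. By Mahler's criterion, one $\Omega$ serves for all $\alpha$. ∎

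### Lemmas for Theorems 4 and 5

Fix a lattice $\Lambda$. For $K\subset\mathbb R^d$, let $\mu(K)$ be the Haar measure of its image in $\mathbb R^d/\Lambda$. This is the probability that a uniformly random grid meets $K$, and it is at most $\operatorname{vol}K$. The next lemma is a weak form of a consequence of Kneser's inequality [15].

**Lemma 5.** *If $K$ is a bounded, open, convex set, symmetric about $0$, with $\mu(K)=p>0$, then every grid of $\Lambda$ meets $(2/p)K$.*

**Proof.** Use the norm with open unit ball $K$. Let $z$ be a shortest point of a grid, and suppose that its length $r$ is positive. By the triangle inequality, $tz/r$ is a shortest point of its own grid for $0\le t\le r$. So the points $2jz/r$, for integers $0\le j\le r/2$, are at mutual distance at least $2$ in the torus. The corresponding translates of the image of $K$ are disjoint, and there are more than $r/2$ of them. Hence $r<2/p$. ∎

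Fix $0<\kappa\le\kappa_0$ and put
$$p=e^2V\kappa\le\frac1{30\,d\log d},\qquad \ell=\lceil\log(3d^2/p)\rceil,\qquad W=d\ell. \tag{4.6}$$
The function $p(1+\log(3d^2/p))$ is increasing in this range, and $\log\log d\le\log d-1$. Since $d\ge2$,
$$epW\le\frac{e\,(1+\log(90d^3\log d))}{30\log d}\le\frac{e\,(4.5+4\log d)}{30\log d}<1. \tag{4.7}$$

Assume for now that $\Lambda$ projects densely to $\mathbb R^m$. Consider the open boxes
$$K(a,b)=\{|x|^m<e^{-a},\ |y|^n<\kappa e^b\},\qquad K^+(a,b)=(1+1/d)K(a,b).$$
As a function of $b$, the measure $\mu(K^+(a,b))$ is continuous, and it tends to $1$ by the density assumption. Moreover
$$\mu(K^+(a,b))\le(1+1/d)^dV\kappa e^{b-a}<pe^{b-a-1}.$$
Starting from any $a_0$, we can therefore choose $a_1,a_2,\dots$ with
$$\mu(K^+(a_i,a_{i+1}))=p,\qquad a_{i+1}\ge a_i+1. \tag{4.8}$$

Write $K_i=K(a_i,a_{i+1})=\{|x|<X_i,\ |y|<Y_i\}$ and $K_i^+=(1+1/d)K_i$. Then
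$$X_{i+1}\le e^{-1/m}X_i,\qquad Y_{i+1}\ge e^{1/n}Y_i, \tag{4.9}$$
and
$$\{(x,y):N(x,y)<\kappa,\ |x|<X_0\}\subseteq\bigcup_{i\ge0}K_i. \tag{4.10}$$
To see (4.10), take $i$ with $a_i<-m\log|x|\le a_{i+1}$ if $x\neq0$, and any large $i$ if $x=0$.

Now let $G_0,G_1,\dots$ be independent, uniformly random grids of $\Lambda$. By Lemma 5 applied to $K_j^+$, we can write
$$G_{j+1}=G_j+(x_j,y_j),\qquad (x_j,y_j)\in(3/p)K_j,$$
where $(x_j,y_j)$ is a Borel function of the difference $G_{j+1}-G_j$ alone. Define $G$ by (2.3). For $i\ge0$ define the truncation
$$G^{(i)}=G_k+\sum_{k\le j<i+m\ell}(x_j,0),\qquad k=\max\{0,\ i-n\ell+1\}.$$
Let $E_i$ be the event that $G^{(i)}$ meets $K_i^+$.

**Lemma 6.** *For each $i\geq 0$:*

(i) *if $G$ meets $K_i$, then $E_i$ occurs;*

(ii) *$\Pr(E_i)=p$;*

(iii) *every event determined by $G_0,\dots,G_{i+m\ell}$, and in particular $E_i$, is independent of the family $(E_j)_{j\ge i+W}$.*

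**Proof.** We have $(1-e^{-1/m})^{-1}\le m+1\le d$, and similarly for $n$. So (4.6) and (4.9) give
$$\sum_{j\ge i+m\ell}|x_j|\le\frac{3d}pe^{-\ell}X_i\le\frac{X_i}d,\qquad \sum_{j\le i-n\ell}|y_j|\le\frac{3d}pe^{-\ell}Y_i\le\frac{Y_i}d. \tag{4.11}$$
By (2.3), $G$ and $G^{(i)}$ differ by a vector in the closure of $K_i/d$. This proves (i).

For $l>k$, the map
$$(G_k,\dots,G_l)\mapsto(G_k,\ G_{k+1}-G_k,\ \dots,\ G_l-G_{l-1})$$
is an automorphism of a compact group, so it preserves Haar measure. Hence $G_k$ is independent of all the $x_j$ with $j\ge k$. It follows that $G^{(i)}$ is uniformly distributed, and (4.8) gives (ii).

For $j\ge i+W$, the event $E_j$ involves only grids of index greater than $j-n\ell\ge i+m\ell$. This proves (iii). ∎

Fix $J\ge1$. Let $H_i$ be the event that no $E_j$ with $i\le j<J$ occurs. The following is the local lemma in the form we need.

**Lemma 7.** *For all $i\ge0$ we have $\Pr(H_i)\ge(1-ep)\Pr(H_{i+1})$. In particular, $\Pr(H_0)>0$.*

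**Proof.** The claim is trivial for $i\ge J$, and we use downward induction. By Lemma 6 and the inductive hypothesis,
$$\Pr(E_i\cap H_{i+1})\le\Pr(E_i\cap H_{i+W})=p\Pr(H_{i+W})\le p(1-ep)^{1-W}\Pr(H_{i+1}).$$
By (4.7), $(1-ep)^{1-W}\le(1-1/W)^{1-W}\le e$. Since $H_i=H_{i+1}\setminus E_i$, the claim follows. ∎

### Proof of Theorem 4

Take $\kappa=\kappa_0$, and first suppose that $\Lambda$ projects densely to $\mathbb R^m$. By Lemmas 6 and 7, for every $J$ some grid misses $K_0,\dots,K_{J-1}$. The boxes are open and the torus is compact, so some grid misses them all. By (4.10), it has no point with $N<\kappa_0$ and $|x|<e^{-a_0/m}$. Letting $a_0\to-\infty$ and using compactness again gives $M(\Lambda)\ge\kappa_0$.

By Kronecker's theorem, the projection is dense unless $\Lambda^*$ has a non-zero vector in $\mathbb R^m\times0$. So the bound holds on a dense set of lattices. Upper semicontinuity of $M$ extends it to all lattices, and the supremum in (2.1) is attained. ∎

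### Proof of Theorem 5

If $\Gamma_A$ is not dense, then $M(A,\gamma)=\infty$ on a non-empty open set and we are done. Otherwise apply the construction to $\Lambda_A$, with $a_0=0$.

Write $G_0=(-\gamma_0,y)+\Lambda_A$, with $(\gamma_0,y)$ uniform in $[0,1)^d$. Then $G=(-\gamma,y)+\Lambda_A$, where $\gamma=\gamma_0-\sum_jx_j$ is bounded.

Let $B\subset\mathbb R^m$ be an open ball of radius $r<1$. Put $i=\lceil m\log(1/r)\rceil$, so that $X_i\le r$. If $\gamma\in B$, then by (4.11) the point
$$\gamma_0-\sum_{j<i+m\ell}x_j$$
lies in the concentric ball $2B$. This last event has probability at most $\operatorname{vol}(2B)$, because $\gamma_0$ is independent of the $x_j$. By Lemma 6(iii), it is independent of $H_{i+W}$. Lemma 7 now gives
$$\Pr(\gamma\in B\mid H_0)\le\operatorname{vol}(2B)\frac{\Pr(H_{i+W})}{\Pr(H_0)}\le\operatorname{vol}(2B)(1-ep)^{-i-W}\ll r^{\,m(1+\log(1-ep))}, \tag{4.12}$$
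with an implied constant independent of $B$ and $J$.

Let $\nu$ be a weak limit point, as $J\to\infty$, of the law of $(\gamma,y)$ conditioned on $H_0$. Its first marginal satisfies the bound (4.12). On its support, the grid $(-\gamma,y)+\Lambda_A$ misses every $K_i$. So $M(A,\gamma)\ge\kappa$ there, by (4.10) and because $|q+y|/|q|\to1$.

The mass distribution principle gives dimension at least $m(1+\log(1-ep))$. Finally $ep<0.066$, so
$$-\log(1-ep)\le\frac{e^3V\kappa}{1-0.066}<22V\kappa. \qquad∎$$

## 5. Inhomogeneous minima of quadratic forms

Let $m=n=1$, with the usual absolute value. A real indefinite binary quadratic form $f$ of discriminant $D$ has inhomogeneous minimum
$$M(f)=\sup_{P\in\mathbb R^2}\ \inf_{z\in\mathbb Z^2}|f(z+P)|.$$
Factoring $f$ identifies it with $\sqrt D\,xy$ on a lattice $\Lambda_f$, so $M(f)=\sqrt D\,M(\Lambda_f)$. By (4.2), $C$ is the best constant in Davenport's inequality $M(f)\ge C\sqrt D$; compare [19, §5].

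Theorem 2 says that $C$ is also the typical value of $\rho(\alpha)$. Duke's theorem supplies an arithmetic counterpart.

**Corollary.** *Let $\varepsilon>0$, and let $D\to\infty$ through fundamental discriminants. The proportion of classes of integral forms of discriminant $D$ with*
$$C\sqrt D\le M(f)<(C+\varepsilon)\sqrt D$$
*tends to $1$.*

**Proof.** The set $\mathcal F=\{\Lambda:M(\Lambda)\ge C+\varepsilon\}$ is closed and $g_s$-invariant. Its complement is non-empty by (4.2), so $\mathcal F$ has Haar measure zero by ergodicity.

The classes of discriminant $D$ give closed $g_s$-orbits of equal length. Duke's theorem [8], in the form proved in [9], states that the normalized length measure on their union converges weakly to Haar probability measure. Hence the measure it gives to the closed set $\mathcal F$ tends to zero. Each orbit lies in $\mathcal F$ or misses it, and the result follows. ∎
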